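\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ccal}{\mathscr{C}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\ical}{\mathcal{I}}
\newcommand{\rcal}{\mathcal{R}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}

\title[De Giorgi's conjecture for integro-differential equations]{Semilinear integro-differential equations: failure of the conjecture of De Giorgi in dimension nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $L_Ku=f(u)$, where $f$ is an odd bistable nonlinearity and $L_K$ is any rotation invariant, uniformly elliptic integro-differential operator with a Lipschitz kernel, of any order $2\gamma\in(0,2)$. We prove that in every dimension $n\geq9$ there is a bounded monotone solution which is not one-dimensional. In $\R^8$ we find a global minimizer which is not one-dimensional, and to which the saddle-shaped solution is asymptotic.

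No extension problem or scale invariance is available for these operators. We construct barriers by bending an exact odd solution away from the Simons cone. Their sign comes from a mean value inequality that holds separately on spheres of each radius.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about bounded solutions of
\begin{equation}\label{eq}
L_Ku=f(u)\quad\text{in }\R^n,\qquad L_Ku(x)=\mathrm{P.V.}\int_{\R^n}\{u(x)-u(y)\}K(x-y)\d y.
\end{equation}
The nonlocal version of a conjecture of De Giorgi asks whether a solution which is increasing in one direction must be \emph{one-dimensional}, that is, a function of $\xi\cdot x$ for some vector $\xi$. Felipe-Navarro and Sanz-Perela \cite{FS1,FS2} developed a theory of saddle-shaped solutions of \eqref{eq} with a view to a counterexample in high dimensions. Here we obtain such a counterexample, in dimension nine, for all the operators they consider.

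We assume that $K$ is radially symmetric and that, for some $\gamma\in(0,1)$ and $0<\lambda\leq\Lambda$,
\begin{equation}\label{K}
\frac{\lambda}{|z|^{n+2\gamma}}\leq K(z)\leq\frac{\Lambda}{|z|^{n+2\gamma}},\qquad|\nabla K(z)|\leq\frac{\Lambda}{|z|^{n+2\gamma+1}}.
\end{equation}
The kernels of \cite{FS1}, which are uniformly elliptic with $K(\sqrt{\tau})$ convex in $\tau$, satisfy \eqref{K}; see \cite[Remark 3.5]{FS1}. We require neither convexity nor monotonicity, and $|z|^{n+2\gamma}K(z)$ may oscillate at every scale. On the nonlinearity we assume
\begin{equation}\label{f}
f\in C^2([-1,1])\text{ is odd},\quad f>0\text{ in }(0,1),\quad f(1)=0,\quad f'(1)<0.
\end{equation}
The model case is $f(u)=u-u^3$. Our main result is the following.

\begin{theorem}\label{Th:Monotone}
Let $n\geq9$ and $\gamma\in(0,1)$. Let $K$ be a radial kernel satisfying \eqref{K}, and let $f$ satisfy \eqref{f}. Then \eqref{eq} has a solution $u:\R^n\to(-1,1)$ with $\partial_{x_n}u>0$ which is not one-dimensional.
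\end{theorem}

The solution is built on the Simons cone. For $x=(x',x'')\in\R^4\times\R^4$ we write
$$s=|x'|,\qquad t=|x''|,\qquad d=(s-t)/\sqrt2,\qquad x^\star=(x'',x').$$
The cone is $\ccal=\{s=t\}$, its two sides are $\ocal=\{s>t\}$ and $\ical=\{s<t\}$, and $d$ is the signed distance to it. A function is \emph{doubly radial} if it depends only on $(s,t)$. Such a function $w$ is \emph{odd} if $w(x^\star)=-w(x)$. We denote by $u_0$ the odd increasing one-dimensional solution with limits $\pm1$.

Let $G'=-f$. A \emph{global minimizer} is a function which, in every ball $B$, minimizes
$$\frac14\iint_{\R^{2n}\setminus(\R^n\setminus B)^2}|w(x)-w(y)|^2K(x-y)\d x\d y+\int_BG(w)\d x$$
among functions with values in $[-1,1]$ and the same exterior datum.

\begin{theorem}\label{Th:Minimizer}
Let $n=8$ and $\gamma\in(0,1)$, and let $K$ and $f$ be as above. Then there is a global minimizer $v$ which is not one-dimensional. It tends to $1$ along every ray in $\ocal$ and to $-1$ along every ray in $\ical$.

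Moreover, let $U$ be a doubly radial odd solution of \eqref{eq} such that $U-u_0(d)\to0$ as $|x|\to\infty$. Then $|v-U|\leq C|x|^{-5/2}$.
\end{theorem}

When $K(\sqrt\tau)$ is strictly convex and $f$ is strictly concave in $(0,1)$, the saddle-shaped solution has the asymptotic behavior required of $U$, by \cite{FS2}. Two questions are left open. We do not prove that the saddle-shaped solution is itself a minimizer. Nor do we identify the limits as $x_n\to\pm\infty$ of the solution in Theorem~\ref{Th:Monotone}.

Let us place these results in the literature. For the Laplacian, Savin \cite{Savin} proved the conjecture for $n\leq8$ when these limits are $\pm1$, and a recent preprint \cite{OpenAI} removes that assumption. The counterexample for $n\geq9$ is due to del Pino, Kowalczyk, and Wei \cite{dPKW}. Jerison and Monneau \cite{JM} showed how to obtain one from a symmetric minimizer in one dimension less. Liu, Wang, and Wei \cite{LWW} constructed such a minimizer in $\R^8$, and Lee and Sarnataro \cite{LS} have now shown that the saddle-shaped solution is one.

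For the fractional Laplacian with $\gamma\geq1/2$, Savin \cite{Savin2} treated $n\leq8$ under the same assumption on the limits. A counterexample by gluing was announced for $\gamma>1/2$ in \cite{CLW}. For the fractional perimeter, the Simons cone in $\R^8$ was shown to be minimizing by Novaga and Paolini \cite{NP} for orders close to one. Del Pino and Wei \cite{dPW} proved this for all orders, and also constructed nonflat entire minimal graphs. All this work on the fractional case concerns one homogeneous kernel. For general kernels the conjecture holds in the plane \cite{HRSV}, and we know of no earlier counterexample.

As in \cite{LWW}, we trap solutions between barriers that lie on the two sides of the cone. These barriers must approach $\ccal$ faster than $|x|^{-2}$. This is much smaller than the error made by using $u_0(d)$ as an approximate solution, and for a general kernel that error has no asymptotic expansion. We therefore first construct an exact odd solution near infinity. We then compose it with a map which sends $\{s^a-t^a=\ell^a\}$ to $\ccal$ and is infinitesimally rigid along this hypersurface. The resulting error is proportional to the displacement, however small the latter is.

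For $\gamma\geq1/2$ the sign of this error is that of the classical mean curvature. For $\gamma<1/2$ it depends on the kernel at all large scales, and we need a geometric inequality for each radius separately (Proposition~\ref{Prop:Mean}). That inequality concerns the function $s^4-t^4$, which De Philippis and Paolini \cite{DPP} used in their proof of the theorem of Bombieri, De Giorgi, and Giusti \cite{BDG}. The passage from $\R^8$ to $\R^9$ follows the idea of \cite{JM}, with a fixed point argument that uses only the barriers.

The paper is organized as follows. Section~\ref{Sec:Mean} contains the geometric inequalities. In Section~\ref{Sec:Odd} we estimate the error of the layer solution and construct the odd solution near infinity. The barriers are built in Section~\ref{Sec:Barriers}, and the two theorems are proved in Section~\ref{Sec:Proofs}. Appendix~\ref{Sec:App} contains a one-dimensional inequality used in Section~\ref{Sec:Mean}.

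\section{Hypersurfaces on one side of the Simons cone}\label{Sec:Mean}

In this section we find hypersurfaces in $\ocal$, asymptotic to $\ccal$, whose curvature has a sign. We begin with the nonlocal statement.

\begin{proposition}\label{Prop:Mean}
Let $P(y)=|y'|^4-|y''|^4$. Let $x\in\ocal$ with $|x|=1$, and set $k=P(x)$. Let $M(\rho)$ be the average of $\sign(P-k)$ over $\partial B_\rho(x)$. Then $M(\rho)\geq0$ for every $\rho>0$, and
\begin{equation}\label{Mlarge}
M(\rho)\geq\frac{9k}{8\rho^6}\Big(\rho^2-\frac76\Big)^2\quad\text{for }\rho\geq1.
\end{equation}
\end{proposition}

\begin{proof}
We may take $x=(se,te)$ with $e\in\mathbb S^3$. By continuity we may assume $t>0$ and $\rho\neq1$. Then $k=s^2-t^2$, and $\kappa:=2st$ satisfies $k^2+\kappa^2=1$. We call a random variable \emph{semicircular} if it has density $\frac2\pi\sqrt{1-Y^2}$ on $[-1,1]$. This is the law of one coordinate on $\mathbb S^3$, and its moments of order $2,4,6$ are $\frac14,\frac18,\frac5{64}$.

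\medskip
\textbf{Small spheres.} Let $\rho<1$. In the orthogonal coordinates $y_1=sy'+ty''$, $y_2=ty'-sy''$, the point $x$ is $(e,0)$. Set $p=|y_1|$, $q=|y_2|$, $S=p^2+q^2$, and $y_1\cdot y_2=pqY$. Then
$$P(y)=S\{k(p^2-q^2)+2\kappa pqY\}.$$
On $\partial B_\rho(x)$, the variable $Y$ is semicircular and independent of $(p,q)$. Hence $M(\rho)$ is the average of $2\Psi(kZ/\kappa)$, where
\begin{equation}\label{Z}
Z=\frac{p^2-q^2-1/S}{2pq},\qquad\Psi(z)=\frac2\pi\int_0^z(1-Y^2)_+^{1/2}\d Y.
\end{equation}

Let $\delta^2=(p-1)^2+q^2$, and let $\theta$ be the angle between $y_1$ and $e$. Then $|y-x|^2=\delta^2+2p(1-\cos\theta)$, and the volume element is a multiple of $p^3q^3\sin^2\theta\d\theta\d p\d q$. Thus, on the sphere, the density of $(\delta,p)$ is proportional to
$$\delta\sqrt{\rho^2-\delta^2}\;\,p^{3/2}q^2\Big(1-\frac{\rho^2-\delta^2}{4p}\Big)_+^{1/2},\qquad|p-1|<\delta<\rho.$$
Fix $\delta$. By Lemma~\ref{Lemma:Circle}, $Z$ changes sign once as $p$ increases, from negative to positive, and $\int\Psi(kZ/\kappa)p^{3/2}q^2\d p\geq0$. The last factor in the density is nondecreasing in $p$, so inserting it preserves this inequality. Hence $M(\rho)\geq0$.

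\medskip
\textbf{Large spheres.} Let $\mu=\rho^2-1>0$. We parametrize the sphere by $y=r\xi$ with $\xi\in\mathbb S^7$, where
$$A=\xi\cdot x,\qquad W=\sqrt{A^2+\mu},\qquad r=A+W.$$
Let $\E$ denote the average in $\xi$, and set $X=|\xi'|^2-|\xi''|^2$ and $g=r^7/W$. The surface measure is $\rho g\d\xi$, and so
\begin{equation}\label{gainloss}
\rho^6M(\rho)=\E[g\sign X]-2\,\E[g\,1_{\{0<r^4X\leq k\}}].
\end{equation}
Set $v=2\xi'\cdot\xi''$. The pair $(X,v)$ has density $\frac3{2\pi}\sqrt{1-X^2-v^2}$ on the unit disc. Moreover,
$$A=c\sqrt{B/2},\qquad B=2|s\xi'+t\xi''|^2=1+kX+\kappa v,$$
where $c$ is semicircular and independent of $(X,v)$.

The even part of $g$ in $A$ is $64A^6+80\mu A^4+24\mu^2A^2+\mu^3$. Its average in $c$ is $\frac58B^3+\frac52\mu B^2+3\mu^2B+\mu^3$. Since $\E|X|=\frac38$, $\E|X|^3=\frac18$, and $\E[|X|v^2]=\frac1{16}$, we have
$$\E[B\sign X]=\tfrac38k,\qquad\E[B^2\sign X]=\tfrac34k,$$
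$$\E[B^3\sign X]=k\big(\tfrac98+\tfrac18k^2+\tfrac3{16}\kappa^2\big)\geq\tfrac54k.$$
Therefore
\begin{equation}\label{gain}
\E[g\sign X]\geq k\big(\tfrac{25}{32}+\tfrac{15}8\mu+\tfrac98\mu^2\big).
\end{equation}

To bound the second term in \eqref{gainloss}, fix $(v,c)$ and let $0<X<\sqrt{1-v^2}$. By the Cauchy--Schwarz inequality $kX\leq1+\kappa v$, so $b:=kX/B\in[0,\frac12]$. We compute $\partial_X(r^4X)=r^4(W+2bA)/W>0$, and hence
$$g\d X=\frac{r^3}{W+2bA}\d(r^4X).$$
If $c\leq0$, the quotient is at most $r^2\leq\mu$. If $c>0$, it is at most
$$8(1-b)A^2+2\mu=4(1+\kappa v)c^2+2\mu.$$
Indeed, with $z=W/A\geq1$ this amounts to
$$(z+2b)\{8(1-b)+2(z^2-1)\}-(z+1)^3\geq0.$$
The left-hand side is concave in $b$. It equals $(z-1)^3$ at $b=0$ and $(z+1)(z-1)^2$ at $b=\frac12$.

Finally, the density of $(X,v)$ is at most $\frac34\cdot\frac2\pi\sqrt{1-v^2}$. Integrating in $r^4X\in(0,k)$, and then in $v$ and $c$, we obtain
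$$2\,\E[g\,1_{\{0<r^4X\leq k\}}]\leq\tfrac32k\big(\tfrac12+\tfrac32\mu\big).$$
Subtracting this from \eqref{gain} gives $\rho^6M(\rho)\geq\frac98k(\mu-\frac16)^2$.
\end{proof}

The classical mean curvature of $\{s^4-t^4=1\}$ decays too fast for our purposes. When $\gamma\geq1/2$ we use a smaller exponent.

\begin{lemma}\label{Lemma:H}
Let $P=s^{7/2}-t^{7/2}$. On $\{P=1\}$ we have $\operatorname{div}(\nabla P/|\nabla P|)\geq c|x|^{-9/2}$ for some $c>0$.
\end{lemma}

\begin{proof}
With $y=\sqrt{t/s}\in[0,1)$, the divergence is $s^{-1}(1+y^{10})^{-3/2}$ times
$$3(1-y^3)(1+y^{10})-\tfrac52y^3(1-y^7)=(1-y)\big\{3(c_4+c_5+c_6)-\tfrac52(\tfrac12c_0+c_1+c_2+c_3)\big\},$$
where $c_j=y^{6-j}+y^{6+j}$. Since $c_j$ is nondecreasing in $j$, the braces are at least $c_6/4\geq1/4$. On $\{P=1\}$, the factor $1-y$ is comparable to $|x|^{-7/2}$.
\end{proof}

\section{An odd solution near infinity}\label{Sec:Odd}

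This section and the next take place in $\R^8$, and we write $L=L_K$. The letters $C$ and $c$ denote positive constants depending only on $K$ and $f$.

\subsection{Preliminaries}
If a function is independent of some variables, $L_K$ acts on it through the integral of $K$ in those variables. The integrated kernel is again radial and satisfies \eqref{K}, with other constants.

We use the following interior estimates \cite{RO}, \cite[Remark 3.5]{FS1}. If $Lw=h$ in $B_1$, then $w\in C^\beta(B_{1/2})$ for $\beta<2\gamma$ when $h$ is bounded. If $h\in C^\alpha$, with $\alpha\in(0,1)$ and $\alpha+2\gamma$ not an integer, then $w\in C^{\alpha+2\gamma}(B_{1/2})$. The norms are controlled by those of $h$, by $\|w\|_{L^\infty(B_1)}$, and by $\int|w|(1+|y|)^{-n-2\gamma}\d y$.

Cozzi and Passalacqua \cite{CP} proved that in dimension one there is an odd increasing solution $u_0$ with limits $\pm1$. It is the only nondecreasing solution with these limits, up to translations, and $u_0'(\tau)\leq C(1+|\tau|)^{-1-2\gamma}$. The strong maximum principle and the interior estimates, applied to $u_0'$, give
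\begin{equation}\label{layer}
u_0'>0,\qquad u_0\in C^{2,\alpha}(\R),\qquad u_0'(\tau)+|u_0''(\tau)|\leq C(1+|\tau|)^{-1-2\gamma}
\end{equation}
for some $\alpha>0$. Since $K$ is radial, $u_0(\nu\cdot x+\tau)$ solves \eqref{eq} for every unit vector $\nu$.

We extend $f$ to an odd $C^2$ function on $\R$ such that $f'\leq-c_0<0$ in the two \emph{wells} $\{\tau\geq1-\delta_0\}$ and $\{\tau\leq-1+\delta_0\}$.

\subsection{Bending the cone}
Let $a=4$ if $\gamma<1/2$, and $a=7/2$ if $\gamma\geq1/2$. For large $\ell$ we set
$$\Sigma_\ell=\{s^a-t^a=\ell^a\},\qquad r=(|x|^2+\ell^2)^{1/2},\qquad\vartheta=(\ell/r)^a.$$
On $\Sigma_\ell$ the distance to $\ccal$ is comparable to $\vartheta r$. We also set
$$\omega(r)=\begin{cases}r^{-2\gamma}&\text{if }\gamma<1/2,\\ r^{-1}\log r&\text{if }\gamma=1/2,\\ r^{-1}&\text{if }\gamma>1/2,\end{cases}\qquad\omega_h(r)=\int_{|z|>h}\min\Big\{\frac{|z|}r,1\Big\}K(z)\d z.$$
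The function $\omega$ is comparable to $\int\min\{|z|,1\}\min\{|z|/r,1\}K\d z$. For $h\geq1$ and $r$ large in terms of $h$, $\omega_h$ is comparable to $h^{-(2\gamma-1)_+}\omega$.

Fix a smooth, doubly radial, odd function $D$. Outside $B_1$ we require it to be homogeneous of degree one, comparable to $d$, and equal to $d$ in a conical neighborhood of $\ccal$.

Let $\sigma=(s+t)/\sqrt2$. For large $\sigma$, the curve $\Sigma_1$ in the $(\sigma,d)$-plane is a graph $d=\psi(\sigma)$, with $\psi$ comparable to $\sigma^{1-a}$ and $\psi^{(j)}=O(\sigma^{1-a-j})$. Let $(\tilde\sigma,\tilde d)$ be its Fermi coordinates, that is, arclength and signed distance, normalized so that $\tilde\sigma-\sigma\to0$ along the curve. For a large constant $A$, cutting off gives a diffeomorphism $\Phi_1$ of $\R^8$, acting only on $(s,t)$, with the following properties. In a conical neighborhood of $\ccal$ outside $B_A$, it sends the point with Fermi coordinates $(\tilde\sigma,\tilde d)$ to the point with $(\sigma,d)=(\tilde\sigma,\tilde d)$. Moreover,
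\begin{equation}\label{Phi}
|\nabla^j(\Phi_1-\mathrm{id})|\leq C(1+|x|)^{1-a-j}\quad\text{for }0\leq j\leq3.
\end{equation}

Let $D_1$ be a doubly radial $C^3$ function which equals $D\circ\Phi_1$ outside $B_A$. We choose it equal to the signed distance to $\Sigma_1$ near $\Sigma_1$, and comparable to that distance everywhere. Let $\chi$ be a smooth radial cutoff, equal to $0$ in $B_{3A}$ and to $1$ outside $B_{4A}$. We rescale:
$$\bar x=\Phi_\ell(x)=\ell\,\Phi_1(x/\ell),\qquad D_\ell(x)=\ell D_1(x/\ell),\qquad\chi_\ell(x)=\chi(x/\ell).$$
There is $c_1>0$ such that $D_\ell$ is the signed distance to $\Sigma_\ell$ wherever $|D_\ell|\leq2c_1r$.

The next lemma concerns the errors
$$\rcal=L(u_0(D))-f(u_0(D)),\qquad\rcal_\ell=L(u_0(D_\ell))-f(u_0(D_\ell)),$$
and their difference $E_\ell(x)=\rcal_\ell(x)-\chi_\ell(\bar x)\rcal(\bar x)$. The factor $\vartheta$ in part (ii) is essential.

\begin{lemma}\label{Lemma:Error}
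\begin{enumerate}
\item[(i)] $|\rcal|\leq C\omega(|x|)$ for $|x|\geq2$. Moreover, $\rcal=o(\omega(|x|))$ as $|x|\to\infty$ with $d$ bounded.
\item[(ii)] $|E_\ell|\leq C\vartheta\omega(r)$ in $\R^8$. For every $h\geq1$, if $\ell$ is large in terms of $h$, then
$$E_\ell\leq-c\,\vartheta\omega_h(r)\quad\text{in }\{|D_\ell|\leq2h\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We estimate three quantities:
\begin{enumerate}
\item[(a)] $I=-\rcal(x)$. In this case we read $r=|x|$, $\vartheta=1$, and $D$ for $D_\ell$.
\item[(b)] $I=-\rcal_\ell(x)$, for $|x|\leq5A\ell$. Here $\vartheta$ is comparable to $1$.
\item[(c)] $I=\rcal(\bar x)-\rcal_\ell(x)$, for $|x|\geq5A\ell$.
\end{enumerate}
Case (a) gives (i), and the three cases together give (ii). Each quantity has the form
$$I=\int\{u_0(\varphi_1(z))-u_0(\varphi_0(z))\}K(z)\d z,\qquad\varphi_1(z)=D_\ell(x+z).$$
In (a) and (b), $\varphi_0(z)=\varphi_1(0)+\nu\cdot z$ for any unit vector $\nu$. In (c), $\varphi_0(z)=D(\bar x+Qz)$ for any orthogonal matrix $Q$. In all cases $\varphi_0(0)=\varphi_1(0)$. We write $\varphi_\tau=\varphi_0+\tau(\varphi_1-\varphi_0)$.

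\medskip
\textbf{Step 1: the upper bound.} Let $\alpha>0$ be small, and let $\tilde K\leq K$ be a nonnegative radial kernel vanishing in $B_{\alpha r}$. Its contribution to $I$ is at most $C_\alpha\vartheta r^{-2\gamma}$ in absolute value. This is clear in (a) and (b). In (c) the contribution equals
\begin{equation}\label{outer}
\int\{u_0(D_\ell)-u_0(D)\}(y)\tilde K(x-y)\d y+\big(u_0(D)*\tilde K\big)(x)-\big(u_0(D)*\tilde K\big)(\bar x).
\end{equation}
The bound follows from $|x-\bar x|\leq C\vartheta r$ and from
\begin{equation}\label{shells}
\int_{B_T}|u_0(D_\ell)-u_0(D)|\leq C\ell^aT^{8-a},\qquad\int_{B_T}|\nabla u_0(D)|\leq CT^7,
\end{equation}
which are consequences of \eqref{layer} and \eqref{Phi}.

Consider now $|z|\leq\alpha r$. If $|D_\ell(x)|\geq c_1r$, we take $Q=\mathrm{Id}$. Then $\varphi_1-\varphi_0=\xi\cdot z+O(\vartheta|z|^2/r)$ with $|\xi|\leq C\vartheta$. By \eqref{layer}, the even part of $u_0(\varphi_1)-u_0(\varphi_0)$ is at most $C\vartheta r^{-1-2\gamma}\min\{|z|^2,|z|\}$. This contributes at most $C\vartheta\omega$.

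If $|D_\ell(x)|\leq c_1r$, both $\varphi_0$ and $\varphi_1$ are distance functions. We choose $\nu$, or $Q=\mathrm{Id}+O(\vartheta)$, so that they have the same gradient at $0$, and we take it to be $e_8$. By \eqref{Phi},
\begin{equation}\label{Taylor}
\varphi_1-\varphi_0=\tfrac12\,z\cdot Bz+O(\vartheta|z|^3/r^2),\qquad|B|\leq C\vartheta/r,\qquad Be_8=0.
\end{equation}
Since $\partial_8\varphi_\tau\geq1/2$, we have $\int_{B_\rho}u_0'(\varphi_\tau)\d z\leq C\min\{\rho^8,\rho^7\}$ for $\rho\leq\alpha r$. Summing over dyadic $\rho$, the contribution of $B_{\alpha r}$ is at most $C\vartheta\omega$. When $\gamma<1/2$ it is at most $C\alpha^{1-2\gamma}\vartheta\omega$.

This proves both upper bounds. From now on $|D_\ell(x)|\leq2h$, with $h$ fixed, and $r\to\infty$.

\medskip
\textbf{Step 2: the case $\gamma\geq1/2$.} In $B_{\alpha r}$ we insert \eqref{Taylor} into
$$u_0(\varphi_1)-u_0(\varphi_0)=(\varphi_1-\varphi_0)\int_0^1u_0'(\varphi_\tau)\d\tau,$$
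and we replace the variable $z_8$ by $\varphi_\tau(z)-\varphi_\tau(0)$. This change leaves $z\cdot Bz$ unchanged. By \eqref{K}, it multiplies $K\d z$ by $1+O(\alpha)$. Using the radial symmetry of $K$, we get
$$I=\frac{\tr B}2\int_{B_{\alpha r}}u_0'(\varphi_1(0)+z_8)\,z_1^2K(z)\d z+O(\alpha\vartheta\omega)+O_\alpha(\vartheta r^{-2\gamma}).$$
The last term is $o(\vartheta\omega)$. The integral is at most $Cr\omega$. It is at least $cr\omega_h$, as one sees by restricting it to $|\varphi_1(0)+z_8|\leq1$.

In case (a), $\tr B=\Delta d=O(h/r^2)$. Since $\alpha$ is arbitrary, $I=o(\omega)$. In cases (b) and (c), $\tr B$ is the mean curvature of $\Sigma_\ell$ at the nearest point, up to $O(h\vartheta/r^2)$. By Lemma~\ref{Lemma:H}, $\tr B\geq c\vartheta/r$. Choosing $\alpha$ small in terms of $h$, we obtain $I\geq c\vartheta\omega_h$.

\medskip
\textbf{Step 3: the case $\gamma<1/2$.} Let $\tilde K$ be $K$ times a smooth radial cutoff, equal to $0$ in $B_{\alpha r}$ and to $1$ outside $B_{2\alpha r}$. By Step 1, $K-\tilde K$ contributes $O(\alpha^{1-2\gamma}\vartheta\omega)$. Let $x_0$ be the point of $\{D_\ell=0\}$ nearest to $x$. We claim that $\tilde K$ contributes
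\begin{equation}\label{sharp}
\int\sign D_\ell(x_0+z)\,\tilde K(z)\d z+o(\vartheta\omega).
\end{equation}

Note first that $\sign d$ has mean zero on every sphere centered on $\ccal$, since some isometry fixes the center and exchanges $\ocal$ and $\ical$. To prove the claim, take a sequence of points and rescale by $r$. By \eqref{K}, the rescaled kernels converge locally uniformly along a subsequence. If $\vartheta$ stays away from zero, \eqref{sharp} follows by dominated convergence.

If $\vartheta\to0$, we divide \eqref{outer} by $\vartheta$. Then $\{u_0(D_\ell)-u_0(D)\}/\vartheta$ converges weakly to a multiple of $|y|^{1-a}\mathcal H^7|_{\ccal}$. Also, $\nabla u_0(D)$ converges weakly to $2\nabla d\,\mathcal H^7|_{\ccal}$, and $(x-\bar x)/\vartheta$ converges to a normal vector. By \eqref{shells}, nothing is lost at the origin or at infinity. The three limits are the same if $u_0$ is replaced by the sign function and $x$ by $x_0$. After these replacements \eqref{outer} is the integral in \eqref{sharp}, which proves the claim.

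In case (a) that integral vanishes, and so $I=o(\omega)$. In cases (b) and (c) we apply Proposition~\ref{Prop:Mean}, rescaled by $|x_0|$. There $k=(\ell/|x_0|)^4$ is comparable to $\vartheta$. Every sphere gives a nonnegative contribution. By \eqref{Mlarge} and \eqref{K}, those of radius between $2|x_0|$ and $3|x_0|$ give at least $c\vartheta\omega$. We conclude by taking $\alpha$ small.
\end{proof}

\subsection{Correcting the layer}
The linearized operator at $u_0(D)$ is invertible on odd functions, because the kernel $u_0'$ of the one-dimensional problem is even. To state this, let $\zeta$ be a smooth radial cutoff, equal to $1$ in $B_1$ and to $0$ outside $B_2$, and set
$$V_R=f'(u_0(D))-\big(1+\|f'\|_{L^\infty(-1,1)}\big)\zeta(x/R).$$

\begin{lemma}\label{Lemma:Linear}
Let $\varpi$ be one of the weights $1$, $\omega(|x|+R)$, $(|x|+R)^{-5}$, with $R$ large. For each continuous, doubly radial, odd $F$ with $|F|\leq\varpi$, the equation $Le-V_Re=F$ has a unique bounded, doubly radial, odd solution. It satisfies $|e|\leq C\varpi$, with $C$ independent of $R$.
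\end{lemma}

\begin{proof}
For a large constant $\tau_0$, the operator $L-V_R+\tau_0$ is invertible in these weighted spaces, by the maximum principle. By the method of continuity it suffices to prove the estimate a priori for $L-V_R+\tau$, uniformly in $\tau\in[0,\tau_0]$. Uniqueness is the case $\varpi=1$.

Suppose that the estimate fails. Then there are $R_j\to\infty$, solutions $e_j$ with $\sup|e_j|/\varpi=1$ and $\sup|F_j|/\varpi\to0$, and points $x_j$ with $|e_j(x_j)|\geq\varpi(x_j)/2$. The ratios $\varpi(x_j+\cdot)/\varpi(x_j)$ tend to $1$ locally. Their tails against $K$ are uniformly small, since $5<8$. Hence a subsequence of $e_j(x_j+\cdot)/\varpi(x_j)$ converges to a bounded solution $\phi\not\equiv0$ of $L\phi=V\phi$ in $\R^8$.

If $|x_j|\leq R_j$ or $|d(x_j)|\to\infty$, then $V$ is negative and bounded away from zero. This forces $\phi=0$. Otherwise, in suitable coordinates, $V=f'(u_0(y_8))-b$ with $b\geq0$, and $\phi$ is odd in $y_8$.

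In this case, choose a slab $\{|y_8|\leq h\}$ outside which $V\leq-c_0$. Let $m\geq0$ be the least number such that $\phi\leq mu_0'(y_8)$ in the slab. Since $u_0'$ is a supersolution, the maximum principle extends this inequality to $\R^8$. If $m>0$, a limit of translates of $\phi$ along the slab touches $mu_0'$. By the strong maximum principle that limit equals $mu_0'$, which is not odd. Thus $\phi\leq0$, and $\phi=0$ by oddness. This is a contradiction.
\end{proof}

\begin{proposition}\label{Prop:Odd}
For every large $R_0$ there is a doubly radial odd function $e$, with $|e|\leq C\omega(|x|+R_0)$, such that $u_\infty=u_0(D)+e$ solves $Lu_\infty=f(u_\infty)$ outside $B_{2R_0}$. Moreover, for some $\beta>\max\{1,2\gamma\}$, we have $e\in C^\beta(\R^8)$ and
\begin{equation}\label{esmall}
\|e\|_{C^\beta(B_1(x))}\to0\quad\text{as }|x|\to\infty.
\end{equation}
\end{proposition}

\begin{proof}
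Write $U_0=u_0(D)$. We solve
$$Le-V_{R_0}e=\big(1-\zeta(x/R_0)\big)\big\{-\rcal+f(U_0+e)-f(U_0)-f'(U_0)e\big\}.$$
By Lemmas~\ref{Lemma:Error}(i) and~\ref{Lemma:Linear}, this is a fixed point problem for a contraction in the set $\{|e|\leq C\omega(|x|+R_0)\}$, when $R_0$ is large. Since $U_0\in C^{2,\alpha}$, the interior estimates bound $e$ in $C^{\beta'}(\R^8)$ for some $\beta'>\max\{1,2\gamma\}$. Then \eqref{esmall} follows by interpolation.
\end{proof}

\section{A family of barriers}\label{Sec:Barriers}

In this section we bend $u_\infty$ into a subsolution whose zero set follows $\Sigma_\ell$. Let $g=\max\{-1,\min\{u_\infty,1\}\}$. This function is Lipschitz, doubly radial, and odd.

\begin{proposition}\label{Prop:Barrier}
If $R_0$ and $\ell_0$ are large, there are bounded functions $w_\ell\in C^\beta(\R^8)$, for $\ell\geq\ell_0$, which are continuous in $(x,\ell)$ and satisfy:
\begin{enumerate}
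\item[(i)] $Lw_\ell<f(w_\ell)$ in $\R^8$;
\item[(ii)] $w_\ell<g$ in $\R^8$;
\item[(iii)] in any given ball, $w_\ell<-1$ for $\ell$ large;
\item[(iv)] $|w_\ell-u_\infty|\leq C_\ell|x|^{1-a}$.
\end{enumerate}
\end{proposition}

We set $e_\ell=\chi_\ell e$ and start from the function
$$W_\ell=u_0(D_\ell)+e_\ell\circ\Phi_\ell,$$
which equals $u_\infty\circ\Phi_\ell$ outside $B_{5A\ell}$. The next lemma shows that the correction $e$ only adds a negligible error.

\begin{lemma}\label{Lemma:Commutator}
As $\ell\to\infty$, uniformly in $\R^8$,
\begin{equation}\label{W}
LW_\ell-f(W_\ell)=E_\ell+o(1)\,\vartheta\Big(\omega(r)+\frac{|D_\ell|}r\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $U_0=u_0(D_\ell(x))$, $\bar e=e(\bar x)$, and $\bar\chi=\chi_\ell(\bar x)$. Where $\bar\chi\neq0$ we have $Le(\bar x)=f(U_0+\bar e)-f(U_0)-\rcal(\bar x)$. Hence $LW_\ell-f(W_\ell)-E_\ell=T_1+T_2+T_3$, with
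\begin{align*}
T_1&=(1-\bar\chi)f(U_0)+\bar\chi f(U_0+\bar e)-f(U_0+\bar\chi\bar e),\\
T_2&=Le_\ell(\bar x)-\bar\chi Le(\bar x)=\int\{\chi_\ell(\bar x)-\chi_\ell(y)\}e(y)K(\bar x-y)\d y,\\
T_3&=L(e_\ell\circ\Phi_\ell)(x)-Le_\ell(\bar x).
\end{align*}

The term $T_1$ vanishes unless $0<\bar\chi<1$. In that region $\vartheta$ is comparable to $1$, and $T_1=O(\omega^2)$.

If $r\leq10A\ell$, then $T_2=o(\omega)$ by \eqref{esmall}. If $r\geq10A\ell$, then $|T_2|\leq Cr^{-8-2\gamma}\int_{B_{4A\ell}}|e|=o(\vartheta\omega)$.

For $T_3$ we use that $\|e_\ell\|_{C^\beta(\R^8)}=o(1)$. If $|x|\leq2A\ell$, then $e_\ell$ vanishes within distance $c\ell$ of $\bar x$, and $T_3=o(\ell^{-2\gamma})$.

Let $|x|\geq2A\ell$. Since $e_\ell$ is doubly radial, we may replace $\Phi_\ell$ by any diffeomorphism $\Phi$ inducing the same map on $(s,t)$. We choose $\Phi$, depending on $x$, so that $\Phi(x)=\bar x$ and $\nabla\Phi(x)$ is within $C\vartheta|D_\ell(x)|/r$ of an orthogonal matrix. If $|D_\ell(x)|\geq c_1r$, the map $\Phi_\ell$ already has this property. Otherwise $\Phi_\ell$ has it in the $(s,t)$-plane, by the definition of Fermi coordinates. In the directions tangent to the two spheres $\mathbb S^3$, it stretches by factors $1+O(\vartheta)$. We cancel these factors at $x$ by diffeomorphisms of the two spheres which are $O(\vartheta)$-close to the identity in $C^2$, and we cut these off outside a region of size $r$ around $x$. The rescaled bounds \eqref{Phi} remain valid for $j\leq2$.

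Changing variables,
$$T_3=\int\{e_\ell(\bar x)-e_\ell(y)\}\big\{K(x-\Phi^{-1}y)\,|\det\nabla\Phi^{-1}(y)|-K(\bar x-y)\big\}\d y.$$
Let $z=y-\bar x$. For $|z|\leq r/4$, by \eqref{K} and the radial symmetry of $K$, the second factor is the sum of two terms. One is even in $z$ and bounded by $C\vartheta|D_\ell(x)|K(z)/r$. The other is bounded by $C\vartheta|z|K(z)/r$. For $|z|\geq r/4$, the second factor is bounded by $C\{\vartheta(x)+\vartheta(y)\}K(z)$. Since $a<8$ and $\beta>\max\{1,2\gamma\}$, we conclude that
$$|T_3|\leq C\|e_\ell\|_{C^\beta}\,\vartheta\Big(\omega+\frac{|D_\ell|}r\Big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Barrier}]
Let $\eta_0$ be a smooth even cutoff, equal to $0$ in $[-1,1]$ and to $1$ outside $[-2,2]$. We define
$$w_\ell=W_\ell-m,\qquad m=\vartheta\,\eta_0\Big(\frac{D_\ell}h\Big)\Big(M\omega(r)+\varepsilon\frac{|D_\ell|}r\Big).$$
The constants are chosen in this order: $\varepsilon$ small, then $M$, $h$, $R_0$, and $\ell_0$ large.

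For $|z|\leq r/2$, the second differences of $m$ are bounded by
$$C\vartheta\big(M\omega\min\{|z|^2/h^2,1\}+\varepsilon\min\{|z|^2/h,|z|\}/r\big).$$
The remaining part of $Lm$ is at most $C\vartheta(M\omega+\varepsilon)r^{-2\gamma}$, because $a+1<8$. Therefore, if $h$ is large in terms of $M$ and $\varepsilon$,
\begin{equation}\label{Lm}
|Lm|\leq C\vartheta(M\omega h^{-2\gamma}+\varepsilon\omega_h)\leq C\varepsilon\vartheta\omega_h.
\end{equation}
Where $m\neq0$, the values $W_\ell$ and $w_\ell$ lie in the same well. Hence
$$Lw_\ell-f(w_\ell)\leq LW_\ell-f(W_\ell)+|Lm|-c_0m.$$
In $\{|D_\ell|\leq2h\}$, Lemma~\ref{Lemma:Error}(ii), \eqref{W}, and \eqref{Lm} bound the right-hand side by $(-c+C\varepsilon+o(1))\vartheta\omega_h<0$. In $\{|D_\ell|\geq2h\}$, they bound it by
$$(C-c_0M)\vartheta\omega+(o(1)-c_0\varepsilon)\vartheta|D_\ell|/r<0.$$
This proves (i).

On any fixed ball, $w_\ell\leq-1-c\varepsilon+o(1)$ as $\ell\to\infty$, which gives (iii). Property (iv) follows from \eqref{Phi}, since $u_\infty$ is Lipschitz.

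We turn to (ii). First, $w_\ell<1$. Otherwise $w_\ell$ would attain a maximum which is at least $1$, against (i). It remains to prove $w_\ell<u_\infty$. If this fails, then by (iv) the function $w_\ell-u_\infty$ attains a nonnegative maximum at some point $x$. We choose $R_0$ so that $\|e\|_\infty$ is small compared with $\varepsilon$ and $\delta_0$. Then $w_\ell<u_\infty$ in $\overline{B_{2R_0}}$, so $u_\infty$ solves the equation at $x$. Thus
$$0\leq L(w_\ell-u_\infty)(x)<f(w_\ell(x))-f(u_\infty(x)).$$
The two values cannot lie in the same well. Hence $u_\infty(x)<1-\delta_0$ and $w_\ell(x)>-1+\delta_0$, which gives $D(x)\leq C$ and $D_\ell(x)\geq-C$.

So $x$ is within bounded distance of both $\ccal$ and $\Sigma_\ell$. In particular, $|x|/\ell$ is large and $|x-\bar x|\leq C$. There $x-\bar x$ is a nonzero vector whose direction is close to $\nabla d$. By \eqref{layer} and \eqref{esmall}, $u_\infty$ is strictly increasing in that direction. Hence $w_\ell(x)\leq u_\infty(\bar x)<u_\infty(x)$, a contradiction.
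\end{proof}

\section{Proofs of the main theorems}\label{Sec:Proofs}

We use the standard solvability of the Dirichlet problem for $L_K$, and the continuity of its solutions up to the boundary; see \cite{RO}. The barriers enter through the following lemma.

\begin{lemma}\label{Lemma:Trap}
Let $v:\R^8\to[-1,1]$ be continuous, with $Lv=f(v)$ in a ball $B_R$ and $v=g$ outside $B_R$. Then
\begin{equation}\label{trap}
w_{\ell_0}(x)\leq v(x)\leq-w_{\ell_0}(x^\star)\quad\text{in }\R^8.
\end{equation}
\end{lemma}

\begin{proof}
By parts (ii) and (iii) of Proposition~\ref{Prop:Barrier}, $w_\ell<v$ for $\ell$ large. Decrease $\ell$ to $\ell_0$. A first contact cannot occur outside $B_R$, by (ii), nor in $B_R$, by (i). The second inequality is the first one applied to $-v(x^\star)$.
\end{proof}

By Proposition~\ref{Prop:Barrier}(iv), any function satisfying \eqref{trap} obeys
\begin{equation}\label{close}
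|v-u_\infty|\leq C|x|^{-5/2}.
\end{equation}
In particular, it tends to $1$ along rays in $\ocal$ and to $-1$ along rays in $\ical$.

\begin{proof}[Proof of Theorem~\ref{Th:Minimizer}]
Let $v_R$ minimize the energy in $B_R$ with exterior datum $g$. It solves the equation in $B_R$, and so it satisfies \eqref{trap}. By the interior estimates, a sequence of the $v_R$ converges locally in $C^1$ as $R\to\infty$. The limit $v$ is a global minimizer and satisfies \eqref{close}. Every half-space $\{\xi\cdot x>0\}$ contains rays of both $\ocal$ and $\ical$. Hence $v$ is not one-dimensional.

Let now $U$ be as in the statement. The difference $\phi=U-u_\infty$ is doubly radial and odd, and it tends to zero at infinity. For $R$ large it solves $L\phi-V_R\phi=b\phi+F$, where $b$ is even and as small as we wish, and $F$ has compact support. We apply Lemma~\ref{Lemma:Linear} with the weights $1$ and $(|x|+R)^{-5}$, and absorb $b\phi$ by a Neumann series. This gives $\phi=O(|x|^{-5})$, and \eqref{close} concludes the proof.
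\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Monotone}]
By adding variables on which the solution does not depend, it suffices to treat $n=9$. We write points as $(x,y)\in\R^8\times\R$, and we apply the previous sections to the kernel integrated in $y$. Fix $R$ and set
$$Z_R=B_R\times\R,\qquad g_b(x,y)=(1-b)g(x)+b\,u_0(y)\quad\text{for }b\in[0,1].$$

\medskip
\textbf{Step 1: a normalized solution in the cylinder.} Consider continuous functions $v:\R^9\to[-1,1]$ which are doubly radial in $x$, nondecreasing in $y$, and satisfy $v(x^\star,-y)=-v(x,y)$. Let $m>\|f'\|_{L^\infty(-1,1)}$. For such a function $v$, let $T_bv$ be the bounded solution of
$$(L_K+m)T_bv=f(v)+mv\ \text{ in }Z_R,\qquad T_bv=g_b\ \text{ outside }Z_R.$$
By the maximum principle, $T_bv$ has the same properties as $v$. It also has a modulus of continuity independent of $v$ and $b$. Let $\mathcal X$ be the set of functions as above having this modulus. It is convex, and compact for locally uniform convergence.

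Let $c_*=u_0(1)/2$, and let $\pi$ be the nearest point projection of $\R$ onto $[0,1]$. The map
$$(v,b)\longmapsto\big(T_bv,\ \pi(b+c_*-v(0,1))\big)$$
is continuous from $\mathcal X\times[0,1]$ to itself. By the Schauder--Tychonoff theorem it has a fixed point $(v_R,b_R)$. Then $v_R$ solves \eqref{eq} in $Z_R$ with datum $g_{b_R}$, and one of the following holds:
\begin{enumerate}
\item[(1)] $v_R(0,1)=c_*$;
\item[(2)] $b_R=0$ and $v_R(0,1)>c_*$;
\item[(3)] $b_R=1$ and $v_R(0,1)<c_*$.
\end{enumerate}
The limits $v_R^\pm$ of $v_R$ as $y\to\pm\infty$ solve the equation in $B_R\subset\R^8$. In case (2) their exterior datum is $g$. By Lemma~\ref{Lemma:Trap} and monotonicity, $v_R(\cdot,y)$ then satisfies \eqref{trap} for every $y$.

\medskip
\textbf{Step 2: case (3) does not occur.} Suppose $b_R=1$. Then $v_R^+=1$ outside $B_R$. Sliding the solutions $u_0(x_1-\tau)$ from $\tau=+\infty$ to $\tau=-\infty$ shows that $v_R^+\equiv1$. By symmetry, $v_R^-\equiv-1$. Thus $v_R\to\pm1$ uniformly as $y\to\pm\infty$.

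Let $\tau\geq0$. If $u_0(y-\tau)-v_R$ is positive somewhere, it attains a positive maximum in $Z_R$. At that point the two functions do not take values in the same well. Hence $y$ is bounded above and $y-\tau$ is bounded below, by constants independent of $\tau$. It follows that $v_R\geq u_0(y-\tau)$ for $\tau$ large, and that violations can only appear in a fixed compact set.

If this inequality holds for some $\tau>0$, it is strict by the strong maximum principle. It therefore holds for slightly smaller $\tau$ as well. We conclude that $v_R\geq u_0(y)$, and so $v_R(0,1)>c_*$.

\medskip
\textbf{Step 3: the limit.} Take a sequence $R\to\infty$ along which the same case, (1) or (2), holds and $v_R$ converges locally uniformly. The limit $u$ solves \eqref{eq} in $\R^9$ and is nondecreasing in $y$. It satisfies $u(0,0)=0$ and $u(0,1)\geq c_*$. By the strong maximum principle, $|u|<1$ and $\partial_yu>0$.

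Suppose that $u$ is one-dimensional. Since it is doubly radial in $x$, its gradient at the origin points along the $y$-axis. Hence $u$ is an odd increasing function of $y$ alone. Its limits are zeros of $f$, so they are $\pm1$ by \eqref{f}. By uniqueness, $u=u_0(y)$. In case (1) this contradicts $u(0,1)=u_0(1)/2$. In case (2) it contradicts \eqref{close} for $u(\cdot,0)$.
\end{proof}

\appendix
\section{An inequality on semicircles}\label{Sec:App}

Here we prove the inequality used for small spheres in Proposition~\ref{Prop:Mean}. Fix $\delta\in(0,1)$. For $p\in(1-\delta,1+\delta)$ set
$$\epsilon=p-1,\qquad q=\sqrt{\delta^2-\epsilon^2},\qquad S=p^2+q^2=1+2\epsilon+\delta^2,$$
$$N=2p^2-S-\frac1S,\qquad T=\frac N{2p}.$$
Primes denote derivatives in $p$, with $\delta$ fixed. Note that $S'=2$, that $p^2\leq S\leq2p$, and that the function $Z$ in \eqref{Z} equals $T/q$.

\begin{lemma}\label{Lemma:Circle}
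The function $Z$ changes sign exactly once, from negative to positive. For every $\tau\geq0$,
$$J(\tau):=\int_{1-\delta}^{1+\delta}\Psi(\tau Z)\,p^{3/2}q^2\d p\geq0.$$
\end{lemma}

\begin{proof}
We have $N'=4p-2+2/S^2>0$, since $S<1$ when $p<1/2$. Also, $N<0$ at $p=1$ and $N>0$ at $p=1+\delta$. Thus $N$ has a single zero $p_0$, and $p_0>1$. Set
$$F=p^{3/2}T=\tfrac12\sqrt p\,N,\qquad\Omega(p)=\int_p^{1+\delta}Fq\d p,\qquad\Gamma=\frac{\Omega}{p^{3/2}q^3},\qquad\Theta=T'+\frac T{2p}.$$

\medskip
\textbf{Step 1: $\Omega(1-\delta)\geq0$.} Let $U_j$ be the Chebyshev polynomials of the second kind, so that $1/S=\sum_j(-\delta)^jU_j(\epsilon/\delta)$. By Rodrigues' formula, $\int\sqrt p\,U_j(\epsilon/\delta)\,q\d p$ has the sign of the $j$th derivative of $\sqrt p$. This sign is $(-1)^{j-1}$ for $j\geq1$. Dropping the terms with $j\geq3$ therefore replaces $1/S$ by $1-2\epsilon+4\epsilon^2-\delta^2$, and gives
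$$\int\sqrt p\,Nq\d p\geq\int_{-\delta}^\delta\sqrt{1+\epsilon}\,(4\epsilon-2\epsilon^2)\,q\d\epsilon=\int_0^\delta2\epsilon^2\Big(\frac4b-b\Big)q\d\epsilon\geq0,$$
where $b=\sqrt{1+\epsilon}+\sqrt{1-\epsilon}\leq2$. It follows that $\Omega>0$ in the open interval.

\medskip
\textbf{Step 2: $\Gamma$ is nonincreasing.} Let $V=p^{3/2}q^3$ and $E=3p^2-2p-S$. Then $V'=-\frac32\sqrt p\,qE$, and so $\Omega'=\frac N{3E}V'$. The quadratic $E$ changes sign once in our interval, from negative to positive, at a point $p_1$. A computation gives
$$\tfrac12S^2(E'N-EN')=\phi(S):=p(3p-2)(S^2-1)-(p-1)(S^3+3S).$$
We check that $\phi\geq0$ for $p^2\leq S\leq2p$. If $p\leq2/3$, then $0\leq p(2-3p)\leq1-p$, and hence $\phi\geq(1-p)(S^3-S^2+3S)\geq0$. If $p\geq2/3$, then $\phi$ is nondecreasing in $S$. This is clear for $p\leq1$. For $p\geq1$ it follows from $S+1/S\leq2p+1/(2p)$. Finally,
$$\phi(p^2)=p(p-1)^2(2+4p+3p^2+2p^3-p^4)\geq0.$$

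Thus $N/E$ is nonincreasing on each side of $p_1$. For $p>p_1$, integrating from the right endpoint gives $\Omega\leq\frac N{3E}V$. For $p<p_1$, integrating from the left endpoint and using Step 1 gives $\Omega\geq\frac N{3E}V$. In both cases $3E\Omega\leq NV$, which is the inequality $\Gamma'\leq0$.

\medskip
\textbf{Step 3: $\Theta(p_0)>0$, and $\Theta-\Theta(p_0)$ has the sign of $p_0-p$.} We compute
$$\Theta=\frac32-\frac{1-S^{-2}}p+\frac{S+1/S}{4p^2},\qquad2p^2\Theta'=3-\frac3{S^2}-\frac{8p}{S^3}-\frac{S+1/S}p.$$
It suffices to show that $\Theta(p_0)>1.3$, and that $\Theta'<0$ wherever $\Theta\geq1.3$.

At $p_0$ we have $S+1/S=2p^2\geq S^2/2$, and hence $1<S<2.4$. There $\Theta=2-(1-S^{-2})/p$. The quantity
$$\frac{(1-S^{-2})^2}{p^2}=\frac{2(1-S^{-2})^2}{S+1/S}$$
is increasing in $S$ for $1<S^2<3+\sqrt{12}$, and it is less than $0.485$ at $S=2.4$. Thus $\Theta(p_0)>1.3$.

If $p\leq7/5$, then $S\leq2p\leq14/5$. By the arithmetic--geometric mean inequality,
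$$3-2p^2\Theta'\geq\frac7{S^2}+\frac{5S}7+\frac{25}{98}\geq3\Big(\frac{25}{28}\Big)^{1/3}+\frac{25}{98}>3.$$
If $7/5\leq p\leq2$, the expression for $\Theta$ is convex in $S$. At $S=p^2$ and at $S=2p$ it equals, respectively,
$$\frac74-\frac1p+\frac1{4p^4}+\frac1{p^5}\qquad\text{and}\qquad\frac32-\frac1{2p}+\frac3{8p^3}.$$
Both are convex in $1/p$. Both are less than $1.29$ at $p=7/5$, and both equal $83/64<1.3$ at $p=2$. Hence $\Theta<1.3$ in this range.

\medskip
\textbf{Step 4: conclusion.} Let $H=T\Gamma'+3\Gamma\Theta$. By Steps 1--3, $H(p_0)>0$ and $F\cdot(H(p_0)-H)\geq0$. For $\tau>0$ let $Q=q^2-\tau^2T^2$, which is negative near both endpoints. The function $g_0=p^{3/2}\Gamma=\Omega/q^3$ satisfies
$$q^2g_0'-3\epsilon g_0=-F,\qquad Tg_0'+3T'g_0=p^{3/2}H.$$
Therefore $(Q_+^{3/2}g_0)'=-Q_+^{1/2}F(1+\tau^2H)$. Integrating, we obtain
$$\big(1+\tau^2H(p_0)\big)\int FQ_+^{1/2}\d p=\tau^2\int F\,(H(p_0)-H)\,Q_+^{1/2}\d p\geq0.$$
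Since $J'(\tau)=\frac2\pi\int FQ_+^{1/2}\d p$ and $J(0)=0$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDG} E. Bombieri, E. De Giorgi, and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969).

\bibitem{CLW} H. Chan, Y. Liu, and J. Wei, \emph{A gluing construction for fractional elliptic equations. Part I: a model problem on the catenoid}, preprint (2017).

\bibitem{CP} M. Cozzi and T. Passalacqua, \emph{One-dimensional solutions of non-local Allen--Cahn-type equations with rough kernels}, J. Differential Equations \textbf{260} (2016).

\bibitem{DPP} G. De Philippis and E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova \textbf{121} (2009).

\bibitem{dPKW} M. del Pino, M. Kowalczyk, and J. Wei, \emph{On De Giorgi's conjecture in dimension $N\geq9$}, Ann. of Math. \textbf{174} (2011).

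\bibitem{dPW} M. del Pino and J. Wei, \emph{Minimality of the Simons cone and entire minimal graphs for the fractional perimeter}, arXiv:2612.00928.

\bibitem{FS1} J.-C. Felipe-Navarro and T. Sanz-Perela, \emph{Semilinear integro-differential equations, I: odd solutions with respect to the Simons cone}, arXiv:1903.05158.

\bibitem{FS2} J.-C. Felipe-Navarro and T. Sanz-Perela, \emph{Semilinear integro-differential equations, II: one-dimensional and saddle-shaped solutions to the Allen--Cahn equation}, arXiv:1905.11431.

\bibitem{HRSV} F. Hamel, X. Ros-Oton, Y. Sire, and E. Valdinoci, \emph{A one-dimensional symmetry result for a class of nonlocal semilinear equations in the plane}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{34} (2017).

\bibitem{JM} D. Jerison and R. Monneau, \emph{Towards a counter-example to a conjecture of De Giorgi in high dimensions}, Ann. Mat. Pura Appl. \textbf{183} (2004).

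\bibitem{LS} S. Lee and L. Sarnataro, \emph{A uniqueness theorem for Allen--Cahn global minimizers asymptotic to the Simons cone}, arXiv:2611.13435.

\bibitem{LWW} Y. Liu, K. Wang, and J. Wei, \emph{Global minimizers of the Allen--Cahn equation in dimension $n\geq8$}, J. Math. Pures Appl. \textbf{108} (2017).

\bibitem{NP} M. Novaga and E. Paolini, \emph{Fractional minimality of the Simons cone for $s$ close to $1$}, arXiv:2611.32338.

\bibitem{OpenAI} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint (2026), github.com/openai/math.

\bibitem{RO} X. Ros-Oton, \emph{Nonlocal elliptic equations in bounded domains: a survey}, Publ. Mat. \textbf{60} (2016).

\bibitem{Savin} O. Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. \textbf{169} (2009).

\bibitem{Savin2} O. Savin, \emph{Rigidity of minimizers in nonlocal phase transitions}, Anal. PDE \textbf{11} (2018); part II, arXiv:1802.01710.

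\end{thebibliography}

\end{document}
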